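\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bD}{\mathbf D}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\len}{\operatorname{length}}
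\newcommand{\diag}{\operatorname{diag}}

\title{Zariski Density of the Weights of the Cuspidal Bianchi Eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p$ an odd prime that splits in $F$. The cuspidal eigenvariety for $\PGL_2/F$ is a curve over a two-dimensional weight space, and Hida showed that its ordinary part lies over the zero locus of a single non-zero power series. We prove that no such equation holds on the whole curve: at every neat tame level, its weights are Zariski dense in a connected component of the weight space. The proof combines an infinite fern at one prime above $p$ with an integral form of Fu's multiplicity bound.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
One of the first global questions about an eigenvariety is to describe its image in the weight space. For the eigencurve of Coleman and Mazur \cite{CM}, each irreducible component covers all but finitely many points of a weight disc. For groups without discrete series, conjectures of Hida and Urban \cite{Hida,Urban} predict that the cuspidal eigenvariety has smaller dimension than the weight space. This is a local statement, and it leaves the global shape of the image open.

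The first case is $\PGL_2$ over an imaginary quadratic field. Here the weight space has dimension two, and classical cusp forms exist only in parallel weights. Hida \cite{Hida} proved that ordinary cuspidal cohomology is torsion over the Iwasawa algebra, so the ordinary weights also satisfy one non-trivial equation. For any fixed bound on the slope, the same holds locally on the weight space, since the cuspidal eigenvariety is a curve. One may therefore ask whether a single analytic equation is satisfied by the cuspidal weights of all slopes at once. It would be a $p$-adic counterpart of the parallel weight condition. In this paper we show that there is no such equation, even locally.

\subsection{Main result}
Let $F$ be an imaginary quadratic field and let $p=\fp_1\fp_2$ be an odd split prime. Let $\wt\colon\cX\to\cW$ be the eigenvariety of \cite{Hansen} for $\PGL_2/F$ and a neat tame level. A point $x\in\cX$ has eigenvalues $T_\fl(x)$ at the good primes $\fl$, and non-zero eigenvalues $U_1(x),U_2(x)$ at $\fp_1,\fp_2$. Its \emph{slopes} are $h_i(x)=v_p(U_i(x))$. The \emph{cuspidal eigenvariety} $\cE$ is the union of the irreducible components of $\cX$ that contain a non-Eisenstein point (Definition~\ref{def:eis}). It is equidimensional of dimension one.

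Let $x_0\in\cX$ have algebraic weight $(k_1,k_2)$, corresponding to $\Sym^{2k_1}\otimes\Sym^{2k_2}$. We say that $x_0$ has \emph{small slope} if $h_i(x_0)<2k_i+1$ for $i=1,2$. For $M\geq1$, let $\Omega_M\subset\cW$ be the closed polydisc of radius $|p|^M$ around $(k_1,k_2)$ defined in Section~\ref{sec:dist}. Let $\cU_M$ be the set of $x\in\cX$ such that
\begin{enumerate}
\item $\wt(x)\in\Omega_M$;
\item $|T_\fl(x)-T_\fl(x_0)|\leq|p|^M$ for every good prime $\fl$;
\item $h_i(x)=h_i(x_0)$ for at least one $i\in\{1,2\}$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $x_0$ be a non-Eisenstein point of algebraic weight and small slope. Then $\wt(\cU_M)$ is Zariski dense in $\Omega_M$ for every $M\geq 1$, and $\cU_M\subset\cE$ for $M$ large.
\end{thm}

Such a point always exists, by base change of Ramanujan's $\Delta$. We obtain the following.

\begin{cor}\label{cor:main}
For every $F$, every odd split prime $p$ and every neat tame level:
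\begin{enumerate}
\item $\wt(\cE)$ is Zariski dense in the connected component of $\cW$ containing $(5,5)$.
\item $\cE$ has an irreducible component in which the classical cuspidal points are not Zariski dense.
\item Either $\cE$ has infinitely many irreducible components, or the image of one of them is Zariski dense in a connected component of $\cW$.
\end{enumerate}
\end{cor}

\begin{rmk}
Suppose that $x_0$ is ordinary. By Hida's theorem, the cuspidal points ordinary at both primes lie over a curve. Theorem~\ref{thm:main} says that those ordinary at one of the two primes already have Zariski dense weights.

The closest earlier results that we know are the following. Calegari and Mazur \cite{CaM} exhibited an ordinary Bianchi family that leaves the parallel line, and Serban \cite{Serban} gave further examples. These rest on computations with particular forms. Ash, Pollack and Stevens \cite{APS} found a similar phenomenon for $\mathrm{GL}_3$. Hansen and Newton \cite{Hansen} determined the dimension of eigenvarieties of defect one at suitable classical points, and Barrera Salazar and Williams \cite{BW} studied the Bianchi eigenvariety near base change points. All of these concern bounded slopes, whereas the density in Theorem~\ref{thm:main} comes from infinitely many branches whose slopes tend to infinity.
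\end{rmk}

\subsection{Partially classical cohomology}
The main input is a bound for cohomology with algebraic coefficients $V_k$ at $\fp_1$ and distribution coefficients $\bD_\kappa$ at $\fp_2$. Theorem~\ref{thm:uniform} says that its part of small slope at $\fp_2$ has bounded dimension, uniformly in $k$ and in $\kappa$ near a fixed algebraic weight. For that algebraic weight itself, this follows from a theorem of Fu \cite{Fu} on torsion Iwasawa modules. To move $\kappa$, we extract from Fu's proof a statement about lattices, which survives congruences modulo a fixed power of $p$.

\subsection{Ideas of the proof}
Suppose that $\wt(\cU_M)$ lies on a curve $Z$. We follow a branch of $\cE$ over $Z$ to a point whose first weight is a large integer $k$. The second weight need not be algebraic, but the point is classical at $\fp_1$, so we may exchange its two refinements there. This is the move behind the infinite fern of Gouv\^ea and Mazur \cite{GM}; see also \cite{Chenevier}. It replaces the slope $s$ at $\fp_1$ by $2k+1-s$ and changes nothing at $\fp_2$. By Newton's lower bound for dimensions, the new point lies on a new branch, which must again lie over $Z$. Repeating the move gives arbitrarily many branches over a single weight, all with the same slope at $\fp_2$. This contradicts the uniform bound.

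\subsection{Structure of the paper}
Section~\ref{sec:eigen} reviews overconvergent cohomology and the eigenvariety. Section~\ref{sec:fu} contains the integral form of Fu's bound, and Section~\ref{sec:uniform} deduces the uniform bound from it. Section~\ref{sec:switch} treats the change of refinement. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}.

\medskip
\noindent\textbf{Notation and conventions.}
We take $v_p(p)=1$. Points of rigid spaces are $\overline{\Q}_p$-points, and we pass to finite extensions of the base field when convenient. The letter $E$ denotes a finite extension of $\Q_p$, with integers $\cO$. Lengths of finite $\cO$-modules are normalized by $\len(\cO/p)=1$.

Let $I\subset\PGL_2(\Z_p)$ be the upper triangular Iwahori subgroup and let $J$ be the kernel of reduction modulo $p$. Since $p$ is odd, $J$ is also the first congruence subgroup of $\mathrm{SL}_2(\Z_p)$. Put $\Lambda=\Z_p[[J]]$.

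The tame level is a neat open subgroup $K^p\subset\PGL_2(\widehat{\cO}_F^{\,p})$. Choose an ideal $\fn$ prime to $p$ such that $K^p$ contains the principal congruence subgroup of level $\fn$. A prime is \emph{good} if it does not divide $\fn p$. Let $\cG$ be the ray class group of $F$ of conductor $\fn p^\infty$. Numbered references to \cite{Fu} and \cite{Hansen} follow the arXiv versions.

\section{Overconvergent cohomology and the Bianchi eigenvariety}\label{sec:eigen}

In this section we collect the facts about $\cX$ that we need.

\subsection{Cohomology of Bianchi manifolds}
For an open subgroup $K\subset\PGL_2(\Z_p)^2$ and a $K$-module $L$, write $H^i(K,L)$ for the cohomology of the locally symmetric space of level $K^pK$ with coefficients in $L$. This space is a finite union of non-compact hyperbolic $3$-manifolds, so it has the homotopy type of a finite $2$-complex. Hence $H^\bullet(K,L)$ is computed by a complex
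\[
L^{a_0}\longrightarrow L^{a_1}\longrightarrow L^{a_2}
\]
whose differentials are matrices over $\Z[K]$ independent of $L$. In particular, \emph{the functor $H^2(K,-)$ is right exact}.

For $k\geq0$, let $V_k$ be the irreducible algebraic representation of $\PGL_2(\Q_p)$ of dimension $2k+1$. We use the following result of Harder \cite{Harder}.

\begin{thm}\label{thm:harder}
If $k_1\neq k_2$, then $H^\bullet(K,V_{k_1}\otimes V_{k_2})$ injects into the cohomology of the Borel--Serre boundary. In particular:
\begin{enumerate}
\item $\dim H^2(K,V_{k_1}\otimes V_{k_2})$ is at most the number of cusps.
\item For $K=I\times I$, every eigensystem has the form $T_\fl\mapsto\chi(\fl)+\mathrm N\fl\cdot\chi(\fl)^{-1}$. Here $\chi$ is a continuous $p$-adic character of $\cG$ whose restriction to $\cO_{F,\fp_i}^\times=\Z_p^\times$ is $u\mapsto u^{\pm k_i}$ or $u\mapsto u^{\pm(k_i+1)}$.
\end{enumerate}
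\end{thm}

\subsection{Distributions}\label{sec:dist}
The weight space $\cW$ parametrizes pairs $(\kappa_1,\kappa_2)$ of continuous characters of $\Z_p^\times$. An integer $k\geq0$ is identified with the \emph{algebraic} character $u\mapsto u^k$. For $M\geq1$, let $B_M(k)$ be the closed disc of characters
\[
u\longmapsto u^k\langle u\rangle^t,\qquad |t|\leq|p|^M,
\]
where $\langle u\rangle$ is the projection of $u$ to $1+p\Z_p$. We set $\Omega_M=B_M(k_1)\times B_M(k_2)$. Every neighbourhood of an algebraic character contains arbitrarily large algebraic characters.

Let $\kappa\in B_1(k)$ take values in $E$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in I$ and $f\in\cO\langle z\rangle$, put
\[
(f|g)(z)=\kappa\Big(\frac{(cz+d)^2}{\det g}\Big)f\Big(\frac{az+b}{cz+d}\Big),
\qquad (f|\diag(p,1))(z)=f(pz).
\]
The monoid generated by $I$ and $\diag(p,1)$ then acts on $\bD_\kappa^\circ=\operatorname{Hom}_{\cO}(\cO\langle z\rangle,\cO)$. Put $\bD_\kappa=\bD_\kappa^\circ[1/p]$. Since $\langle u\rangle^t=\exp(t\log\langle u\rangle)$, we have an equality of modules over this monoid
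\begin{equation}\label{eq:cong}
\bD^\circ_\kappa/p^M=\bD^\circ_k/p^M\qquad\text{for }\kappa\in B_M(k).
\end{equation}

In weight $k$, the polynomials of degree at most $2k$ are stable. Their dual is a lattice $V_k^\circ$ in $V_k$, defined over $\Z_p$, on which $\diag(p,1)$ acts as $p^k$ times its algebraic action. Restriction of distributions gives an exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow\bD_k'\longrightarrow\bD_k^\circ\longrightarrow V_k^\circ\longrightarrow0,
\qquad \diag(p,1)\,\bD_k'\subset p^{2k+1}\bD_k'.
\end{equation}
The inclusion holds because the elements of $\bD'_k$ vanish on $1,z,\dots,z^{2k}$.

For a pair $\kappa=(\kappa_1,\kappa_2)$ of such characters, $\bD_\kappa$ denotes the dual of $E\langle z_1,z_2\rangle$ with the corresponding action in each variable. The operator $U_i$ is attached to $\diag(p,1)$ at $\fp_i$.

The operator $U_1U_2$ is induced by a compact operator on cochains with values in $\bD_\kappa$. With values in $V_k\otimes\bD_{\kappa_2}$, this is already true of $U_2$. The cohomology therefore has slope decompositions, with finite-dimensional parts of bounded slope cut out by continuous projectors on cochains. Taking such parts preserves exact sequences. Moreover, the finite slope cohomology of $\bD_\kappa$ agrees with that of the locally analytic distributions of weight $\kappa$. See \cite{Urban,Hansen} for these facts, and \cite{BW2} for partially algebraic coefficients in general.

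Applying \eqref{eq:ses} at both primes gives the usual \emph{control theorem}: an eigensystem with $h_i<2k_i+1$ for $i=1,2$ occurs in $H^\bullet(I\times I,\bD_{(k_1,k_2)})$ if and only if it occurs in $H^\bullet(I\times I,V_{k_1}\otimes V_{k_2})$.

\subsection{The eigenvariety}
We give $\cX$ its reduced structure. The following summarizes the construction in \cite{Hansen}; see Theorems 1.1.2 and 1.1.6 there. The last part is due to Newton.

\begin{thm}\label{thm:hansen}
\begin{enumerate}
\item The points of $\cX$ of weight $\kappa$ are the eigensystems for the $T_\fl$, $U_1$ and $U_2$, with $U_1U_2\neq0$, that occur in the overconvergent cohomology of weight $\kappa$.
\item Every point of $\cX$ has an affinoid neighbourhood that is finite over an affinoid open of $\cW$. The map $\wt$ factors through a finite map to a Fredholm hypersurface over $\cW$.
\item Let $l(x)$ be the difference between the largest and the smallest degree in which $x$ occurs. Every irreducible component of $\cX$ through $x$ has dimension at least $2-l(x)$.
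\end{enumerate}
\end{thm}

\begin{lem}\label{lem:local}
Let $x\in\cX$ and $M\geq1$.
\begin{enumerate}
\item The point $x$ occurs only in degrees $1$ and $2$. In particular $l(x)\leq1$.
\item For every sufficiently small closed polydisc $\Omega'$ around $\wt(x)$, there is an affinoid neighbourhood $\cN$ of $x$, finite over $\Omega'$, on which $h_1$ and $h_2$ are constant and $|T_\fl-T_\fl(x)|\leq|p|^M$ for all good $\fl$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Only $H^0$ has to be excluded. The fundamental group of each component contains the translations by a non-zero ideal of $\cO_F$, and this ideal has open closure in $\Z_p^2$. An invariant locally analytic distribution therefore vanishes on all derivatives $\partial f/\partial z_1$. Every locally analytic function is such a derivative.

(2) Start from a neighbourhood as in Theorem~\ref{thm:hansen}(2). As $\Omega'$ shrinks, the connected components through $x$ of the preimages of $\Omega'$ form a basis of neighbourhoods of $x$. The slopes are locally constant because $U_1$ and $U_2$ are units. The $T_\fl$ preserve integral cohomology, so they are bounded by $1$. On a reduced affinoid the supremum norm is equivalent to any residue norm. Hence the $T_\fl$ lift to a bounded subset of a Tate algebra, and they are equicontinuous.
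\end{proof}

\subsection{The cuspidal part}

\begin{dfn}\label{def:eis}
A point $x\in\cX$ is \emph{Eisenstein} if $\fl\mapsto T_\fl(x)$ is induced by a continuous function $\cG\to\mathbb C_p$.
\end{dfn}

The systems in Theorem~\ref{thm:harder}(2) are Eisenstein. The property is preserved under limits that are uniform in $\fl$.

\begin{lem}\label{lem:curve}
Every point on a two-dimensional irreducible component of $\cX$ is Eisenstein. Hence $\cE$ is equidimensional of dimension one.
\end{lem}

\begin{proof}
Let $Y$ be such a component. It is finite and surjective over an irreducible component of a Fredholm hypersurface. So $\wt(Y)$ is Zariski open in a component of $\cW$ (see \cite{Conrad}), and $Y$ has a point of algebraic weight. Choose a neighbourhood of this point in $Y$ that is finite over a polydisc and has constant slopes. The points of small slope and non-parallel algebraic weight are Zariski dense in it, and hence in $Y$. By the control theorem, they have the form given in Theorem~\ref{thm:harder}(2).

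Consider the pairs $(y,\chi)$, where $y\in Y$ has weight $(\kappa_1,\kappa_2)$ and $\chi$ is a character of $\cG$ that restricts at $\fp_i$ to $\kappa_i(u)^{\pm1}$ or $(u\kappa_i(u))^{\pm1}$. They form a rigid space finite over $Y$. The equations $T_\fl(y)=\chi(\fl)+\mathrm N\fl\cdot\chi(\fl)^{-1}$ cut out a closed subspace. Its image in $Y$ is closed and Zariski dense, so it is all of $Y$. This proves the first claim. The second follows from Theorem~\ref{thm:hansen}(3) and Lemma~\ref{lem:local}(1).
\end{proof}

\section{An integral form of Fu's bound}\label{sec:fu}

\subsection{The setup and goal}
Let $A$ be the universal enveloping algebra of $\mathfrak{sl}_2(\Z_p)$ and let $\widehat A$ be its $p$-adic completion. Writing elements of $J$ as exponentials gives a homomorphism $\Lambda\to\widehat A$; see \cite{AW,Fu}. Let $L_k$ be the image of $A$ in $\operatorname{End}(\Sym^{2k}\Z_p^2)$. Under left multiplication it is a $\Lambda$-module, and
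\begin{equation}\label{eq:Lk}
L_k[1/p]\cong V_k^{\oplus(2k+1)}.
\end{equation}
We prove the following. The argument is that of \cite[Theorem 3.2]{Fu}, with the torsion recorded.

\begin{prop}\label{prop:fu}
Let $N$ be a finitely generated torsion right $\Lambda$-module. There are integers $c,C_0\geq0$ such that, for every $k\geq0$, the $\Z_p$-module $p^c(N\otimes_\Lambda L_k)$ is generated by $C_0(2k+1)$ elements.
\end{prop}

\subsection{Fu's results}
For $\lambda\in\Z_p$, let $A_\lambda$ be the quotient of $A$ in which the Casimir element $\frac12h^2+ef+fe$ equals $\lambda$. Let $F_jA_\lambda$ be its Poincar\'e--Birkhoff--Witt filtration.

\begin{thm}[Fu]\label{thm:fu}
\begin{enumerate}
\item If $N$ is a finitely generated right $\Lambda$-module of rank $r$, then $\dim_{\Q_p}N\otimes_\Lambda V_k=r(2k+1)+O(1)$.
\item For every $\lambda\in\Z_p$, the map from $\Lambda$ to the $p$-adic completion of $A_\lambda$ is injective.
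\item The ring $A_\lambda$ is free over $\Z_p$, and $A_\lambda/p$ is a domain. The submodule $F_jA_\lambda$ is a direct summand of rank $(j+1)^2$.
\item For $\lambda=2k(k+1)$, the map $F_{2k}A_\lambda\to L_k$ is an isomorphism.
\end{enumerate}
\end{thm}

These are Theorem 1.4, Theorem 1.5, Lemma 3.3 and Proposition 3.4 of \cite{Fu}.

\subsection{Proof of Proposition~\ref{prop:fu}}
The module $N$ is a quotient of a finite direct sum of modules $\Lambda/\delta\Lambda$ with $\delta\neq0$. So we may assume that $N=\Lambda/\delta\Lambda$, and then $N\otimes_\Lambda L_k=L_k/\delta L_k$.

By Theorem~\ref{thm:fu}(2), for each $\lambda$ the image of $\delta$ in $A_\lambda/p^c$ is non-zero for some $c$. This condition depends only on $\lambda$ modulo $p^c$. Since $\Z_p$ is compact, one value of $c$ works for all $\lambda$. Choose $\delta_0\in A$ with $\delta\equiv\delta_0\pmod{p^c\widehat A}$, and let $a$ be its filtration degree.

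Put $n=2k$ and $\lambda=2k(k+1)$, and suppose that $n\geq a$. Let $u\in F_{n-a}A_\lambda$ be indivisible by $p$. Since $A_\lambda/p$ is a domain, the element $\delta_0u\in F_nA_\lambda$ is not divisible by $p^c$. By Theorem~\ref{thm:fu}(4), it follows that $\delta u\notin p^cL_k$. Hence the map
\[
F_{n-a}A_\lambda\longrightarrow L_k,\qquad u\longmapsto\delta u
\]
is injective, and its elementary divisors divide $p^c$. Multiplying its cokernel by $p^c$ leaves a free module of rank
\[
(n+1)^2-(n-a+1)^2\leq2a(n+1).
\]
The module $L_k/\delta L_k$ is a quotient of this cokernel. If $n<a$, then $L_k$ itself has rank $(n+1)^2\leq a(n+1)$. So $C_0=2a$ works in both cases.\qed

\section{A uniform bound for partially classical cohomology}\label{sec:uniform}

\subsection{The setup and goal}
In this section, the superscript $\leq h$ denotes the part of slope at most $h$ for $U_2$. No condition is imposed at $\fp_1$.

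\begin{thm}\label{thm:uniform}
Let $k_2\geq0$ and let $h$ be a rational number with $0\leq h<2k_2+1$. There are constants $M_0$ and $C$ such that
\[
\dim H^2(I\times I,V_k\otimes\bD_\kappa)^{\leq h}\leq C
\]
for all $k\geq0$ and all $\kappa\in B_{M_0}(k_2)$. The same holds with the two primes exchanged.
\end{thm}

\subsection{A torsion Iwasawa module}
Put
\[
N=H^2(J\times I,\Lambda\otimes V_{k_2}^\circ),
\]
where $J$ acts on $\Lambda$ by left multiplication. This is a finitely generated right $\Lambda$-module. Since $H^2$ is the cokernel of a matrix over the group ring, every $\Lambda$-module $L$ satisfies
\begin{equation}\label{eq:N}
N\otimes_\Lambda L=H^2(J\times I,L\otimes V_{k_2}^\circ).
\end{equation}

\begin{lem}\label{lem:torsion}
The $\Lambda$-module $N$ is torsion.
\end{lem}

\begin{proof}
By \eqref{eq:N} and Theorem~\ref{thm:harder}(1), the dimension of $N\otimes_\Lambda V_k$ is bounded for $k\neq k_2$. By Theorem~\ref{thm:fu}(1), the rank of $N$ is zero.
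\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}
Let $c$ and $C_0$ be the constants that Proposition~\ref{prop:fu} attaches to $N$. Put $e=2k_2+1$. Choose an integer $j\geq1$ with $j(e-h)\geq c+1$, and set
\[
M_0=je,\qquad C=M_0C_0.
\]

Let $\kappa\in B_{M_0}(k_2)$ take values in $E$. Restriction from $I\times I$ to $J\times I$ is injective in characteristic zero and commutes with $U_2$. So it suffices to bound
\[
m=\dim_EH^2(J\times I,V_k\otimes\bD_\kappa)^{\leq h}.
\]
Let $\cL$ be the image of $H^2(J\times I,L_k\otimes\bD^\circ_\kappa)$ under the projection to $H^2(J\times I,L_k\otimes\bD_\kappa)^{\leq h}$. The projector is continuous on cochains, so $\cL$ is a $U_2$-stable $\cO$-lattice. By \eqref{eq:Lk}, its rank is $d=(2k+1)m$.

By \eqref{eq:cong} and right exactness, there is a $U_2$-equivariant surjection
\[
H^2(J\times I,L_k\otimes\bD^\circ_{k_2})\longrightarrow\cL/p^{M_0}\cL.
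\]
Let $P$ be the image of $H^2(J\times I,L_k\otimes\bD'_{k_2})$ in $\cL/p^{M_0}\cL$, and let $Q$ be the quotient of $\cL/p^{M_0}\cL$ by $P$. We estimate the length of $Q$ in two ways.

By \eqref{eq:ses}, the operator $U_2$ on $H^2(J\times I,L_k\otimes\bD'_{k_2})$ is $p^e$ times an endomorphism. As $M_0=je$, the operator $U_2^j$ kills $P$. The kernel and the cokernel of $U_2^j$ on the finite module $\cL/p^{M_0}\cL$ have the same length. Therefore
\[
\len P\leq v_p\big(\det(U_2^j\mid\cL)\big)\leq jhd,
\]
and so
\begin{equation}\label{eq:lower}
\len Q\geq j(e-h)d\geq(c+1)d.
\end{equation}

On the other hand, \eqref{eq:ses} and \eqref{eq:N} show that $Q$ is a quotient of $(N\otimes_\Lambda L_k)\otimes_{\Z_p}\cO$. Thus $p^cQ$ is generated by $C_0(2k+1)$ elements, and it is killed by $p^{M_0}$. The module $Q/p^cQ$ is generated by $d$ elements. Hence
\begin{equation}\label{eq:upper}
\len Q\leq cd+M_0C_0(2k+1).
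\end{equation}
Comparing \eqref{eq:lower} and \eqref{eq:upper} gives $d\leq C(2k+1)$, that is, $m\leq C$.\qed

\section{Changing the refinement at one prime}\label{sec:switch}

We now show that the move of the infinite fern is available at $\fp_1$, whether or not the weight at $\fp_2$ is algebraic. We work in degree two so that the new point may have critical slope.

\begin{prop}\label{prop:switch}
Let $\kappa=(k,\kappa_2)$, with $k$ algebraic and $\kappa_2\in B_1(k_2)$ for some $k_2\geq0$. Let $x\in\cX$ be a point of weight $\kappa$ that occurs in $H^2(I\times I,\bD_\kappa)$, and suppose that $h_1(x)<k$.
\begin{enumerate}
\item The eigensystem of $x$ occurs in $H^2(I\times I,V_k\otimes\bD_{\kappa_2})$.
\item There is a point $x'\in\cX$ of weight $\kappa$ with
\[
T_\fl(x')=T_\fl(x)\ \text{for all good }\fl,\qquad U_2(x')=U_2(x),\qquad U_1(x')=p^{2k+1}/U_1(x).
\]
\end{enumerate}
\end{prop}

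\begin{proof}
Restrict distributions to the functions that are polynomial of degree at most $2k$ in $z_1$. This gives a surjection $\bD_\kappa\to V_k\otimes\bD_{\kappa_2}$, with kernel $\bD''$, say. We obtain a Hecke-equivariant exact sequence
\[
H^2(I\times I,\bD'')\longrightarrow H^2(I\times I,\bD_\kappa)\longrightarrow H^2(I\times I,V_k\otimes\bD_{\kappa_2})\longrightarrow0.
\]
All three terms have slope decompositions for $U_1U_2$. So the sequence remains exact on the generalized eigenspaces of any finite slope eigensystem. As in \eqref{eq:ses}, the operator $p^{-2k-1}U_1$ preserves the cohomology of the unit ball of $\bD''$. Every finite slope eigensystem in the first term therefore has $h_1\geq2k+1$. This proves (1).

Let $H\subset H^2(I\times I,V_k\otimes\bD_{\kappa_2})\otimes\overline{\Q}_p$ be the generalized eigenspace on which the $T_\fl$ and $U_2$ have the eigenvalues of $x$. It is finite-dimensional because $U_2(x)\neq0$. Since $V_k$ is a representation of all of $\PGL_2(\Q_p)$, the Iwahori--Hecke algebra at $\fp_1$ acts on $H$. The operator $U_1$ is $p^k$ times the double coset $[I\diag(p,1)I]$.

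The simple modules over this algebra are the Iwahori invariants of the following representations of $\PGL_2(\Q_p)$:
\begin{itemize}
\item an unramified twist of the Steinberg representation, where $U_1=\pm p^k$;
\item an unramified character, where $U_1=\pm p^{k+1}$;
\item an irreducible unramified principal series, where $U_1$ has two eigenvalues with product $p^{2k+1}$.
\end{itemize}
By (1), some simple subquotient of $H$ has $U_1(x)$ as an eigenvalue. Since $h_1(x)<k$, it is of the third kind. Thus the eigensystem described in (2) occurs in $H$. By the exact sequence it occurs in $H^2(I\times I,\bD_\kappa)$, so it defines a point of $\cX$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\cU_M$ contained an Eisenstein point for every $M$, then $x_0$ would be a uniform limit of Eisenstein systems, and hence Eisenstein. So $\cU_M\subset\cE$ for large $M$.

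Suppose that a non-zero $\Phi\in\cO(\Omega_M)$ vanishes on $\wt(\cU_M)$. The restriction of $\Phi$ to a smaller polydisc is still non-zero, so we may increase $M$. We may thus assume that Theorem~\ref{thm:uniform} holds on $B_M(k_2)$ with $h=h_2(x_0)$, and on $B_M(k_1)$ with $h=h_1(x_0)$ and the primes exchanged. Let $C$ be a constant that serves for both. Let $Z\subset\Omega_M$ be the reduced zero locus of $\Phi$. It is an affinoid curve, so it has finitely many singular points.

\medskip
\noindent\textbf{Step 1: every point of $\cU_M$ moves along $Z$.}
Let $x\in\cU_M$. Choose $\Omega'\subset\Omega_M$ and $\cN$ as in Lemma~\ref{lem:local}(2). Then $\cN\subset\cU_M$, so $\cN$ is finite over $Z\cap\Omega'$ and has dimension at most one. By Theorem~\ref{thm:hansen}(3) and Lemma~\ref{lem:local}(1), we have $l(x)=1$, and $\cN$ has dimension one at $x$. Therefore:
\begin{enumerate}
\item[(a)] $x$ occurs in degree two;
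\item[(b)] there is an irreducible component of $Z\cap\Omega'$ through $\wt(x)$, each point of which is the weight of a point of $\cU_M$ with the same two slopes as $x$.
\end{enumerate}
If $\wt(x)$ is a smooth point of $Z$, the component in (b) is a neighbourhood of $\wt(x)$ in $Z$.

\medskip
\noindent\textbf{Step 2: the choice of a prime.}
Apply (b) to $x_0$, and let $Z_0$ be the resulting irreducible curve through $(k_1,k_2)$. At least one of the coordinates $\kappa_1,\kappa_2$ is non-constant on $Z_0$. Our hypotheses are symmetric in the two primes, so we may assume that $\kappa_1$ is non-constant. Put $h=h_2(x_0)$. For $y\in Z$, define
\[
\cS(y)=\{h_1(x):x\in\cU_M,\ \wt(x)=y,\ h_2(x)=h\}.
\]
Call $y\in Z$ \emph{admissible} if it is a smooth point of $Z$, the character $\kappa_1(y)$ is algebraic, and $\kappa_1$ is not constant on any neighbourhood of $y$ in $Z$.

A non-constant analytic function on an irreducible curve is an open map on $\overline{\Q}_p$-points. Hence $\kappa_1(Z_0)$ contains infinitely many algebraic characters. Discarding the singular points of $Z$, we find an admissible point $y\in Z_0$. It satisfies $h_1(x_0)\in\cS(y)$.

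We also have the following.
\begin{itemize}
\item[$(*)$] Let $y$ be admissible and let $S\subset\cS(y)$ be finite and non-empty. Then there is an admissible $y'$ with $S\subset\cS(y')$ and $\kappa_1(y')=k$ for some integer $k>\max S$.
\end{itemize}
Indeed, apply (b) to one point over $y$ for each element of $S$. This gives a neighbourhood of $y$ in $Z$ on which $\cS$ contains $S$. We may take this neighbourhood to be a smooth connected affinoid. Then $\kappa_1$ is nowhere locally constant on it. Its image under $\kappa_1$ is a neighbourhood of an algebraic character, so it contains arbitrarily large ones.

\medskip
\noindent\textbf{Step 3: producing many slopes.}
We claim that for every $n\geq1$ there is an admissible $y$ with $\#\cS(y)\geq n$. Step 2 gives the case $n=1$. Suppose that $y$ is admissible and $S\subset\cS(y)$ has $n$ elements. Take $y'$ and $k$ as in $(*)$. Pick $s\in S$ and a point $x\in\cU_M$ over $y'$ with slopes $(s,h)$. By (a), Proposition~\ref{prop:switch}(2) applies to $x$. The resulting point $x'$ has the same weight and the same eigenvalues of the $T_\fl$ and $U_2$ as $x$, so it lies in $\cU_M$. Hence
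\[
2k+1-s\in\cS(y').
\]
This number exceeds $k$, so it does not belong to $S$. Thus $\#\cS(y')\geq n+1$, and the claim follows.

\medskip
\noindent\textbf{Step 4: the contradiction.}
By Step 3 and $(*)$, there are a point $y=(k,\kappa_2)\in Z$ and a set $S\subset\cS(y)$ with more than $C$ elements, all smaller than $k$. By (a) and Proposition~\ref{prop:switch}(1), each element of $S$ is the valuation of an eigenvalue of $U_1$ on
\[
H^2(I\times I,V_k\otimes\bD_{\kappa_2})^{\leq h}.
\]
This space therefore has dimension greater than $C$. Since $\kappa_2\in B_M(k_2)$, this contradicts Theorem~\ref{thm:uniform}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The base change of $\Delta$ to $F$ is cuspidal and everywhere unramified, and it contributes to cohomology with coefficients in $V_5\otimes V_5$. At each $\fp_i$, choose a root of $X^2-\tau(p)X+p^{11}$ of valuation at most $11/2$. By the control theorem, this gives a point $x_0\in\cX$ of weight $(5,5)$ and small slope.

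If $x_0$ were Eisenstein, the Chebotarev density theorem would show that the trace of the $p$-adic Galois representation of $\Delta$, restricted to $\mathrm{Gal}(\overline F/F)$, factors through an abelian quotient. This is impossible, because that restriction is absolutely irreducible \cite{Ribet}. So Theorem~\ref{thm:main} applies to $x_0$.

A connected component of $\cW$ is irreducible, so (1) follows. Classical cuspidal points, with any nebentypus, have weights on the closed curve where $\kappa_1$ and $\kappa_2$ have the same derivative at $1$. By (1), some irreducible component of $\cE$ does not lie over this curve, which proves (2). Finally, an irreducible space is not a finite union of proper closed analytic subsets, which proves (3).
\end{proof}

\begin{rmk}
\begin{enumerate}
\item We do not determine which alternative holds in Corollary~\ref{cor:main}(3). A change of refinement may move a point to another irreducible component, and our argument does not control this. In particular, we do not prove that a single component has Zariski dense image.
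\item The assumption that $p$ splits is used to change the refinement at one prime while the slope at the other stays fixed. We make no claim for inert or ramified $p$.
\end{enumerate}
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AW}
K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. (2) \textbf{178} (2013), 453--557.

\bibitem{APS}
A.~Ash, D.~Pollack and G.~Stevens, \emph{Rigidity of $p$-adic cohomology classes of congruence subgroups of $\mathrm{GL}(n,\Z)$}, Proc. Lond. Math. Soc. (3) \textbf{96} (2008), 367--388.

\bibitem{BW}
D.~Barrera Salazar and C.~Williams, \emph{Families of Bianchi modular symbols: critical base-change $p$-adic $L$-functions and $p$-adic Artin formalism}, Selecta Math. (N.S.) \textbf{27} (2021).

\bibitem{BW2}
D.~Barrera Salazar and C.~Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, Math. Z. \textbf{299} (2021), 961--995.

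\bibitem{CaM}
F.~Calegari and B.~Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu \textbf{8} (2009), 99--177.

\bibitem{Chenevier}
G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{44} (2011), 963--1019.

\bibitem{CM}
R.~Coleman and B.~Mazur, \emph{The eigencurve}, in: Galois Representations in Arithmetic Algebraic Geometry, London Math. Soc. Lecture Note Ser. 254, Cambridge Univ. Press, 1998, 1--113.

\bibitem{Conrad}
B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999), 473--541.

\bibitem{Fu}
W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. (2) \textbf{200} (2024); arXiv:2201.11190.

\bibitem{GM}
F.~Gouv\^ea and B.~Mazur, \emph{On the density of modular representations}, in: Computational Perspectives on Number Theory, AMS/IP Stud. Adv. Math. 7, Amer. Math. Soc., 1998, 127--142.

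\bibitem{Hansen}
D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, with an appendix by J.~Newton, J. Reine Angew. Math. \textbf{730} (2017), 1--64; arXiv:1412.1533.

\bibitem{Harder}
G.~Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\mathrm{GL}_2$}, Invent. Math. \textbf{89} (1987), 37--118.

\bibitem{Hida}
H.~Hida, \emph{$p$-adic ordinary Hecke algebras for $\mathrm{GL}(2)$}, Ann. Inst. Fourier \textbf{44} (1994), 1289--1322.

\bibitem{Ribet}
K.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in: Modular Functions of One Variable V, Lecture Notes in Math. 601, Springer, 1977, 17--51.

\bibitem{Serban}
V.~Serban, \emph{A finiteness result for $p$-adic families of Bianchi modular forms}, J. Number Theory \textbf{233} (2022), 405--431.

\bibitem{Urban}
E.~Urban, \emph{Eigenvarie
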